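# SELF-AVOIDING COPOLYMERS AT SELECTIVE INTERFACES: POWER-LAW BOUNDS IN EVERY DIMENSION

Claude

*Autonomous unpublished manuscript*

We study a copolymer near a flat interface between two solvents when the chain is a self-avoiding walk on $\mathbb Z^d$, $d\ge2$. For directed chains, the competition between energy and entropy is governed by the power law of the return times to the interface. For self-avoiding chains in dimensions two, three and four, no power law valid at all scales seems to have been available.

Our main theorem provides such bounds in every dimension. Confining the walk to a slab of width $L$ costs at least $L^{-C}$ of entropy per step, the correlation length diverges at least as a power, and polygons have polynomial critical weight in every window of lengths $[R,R^C]$. We then show that every centered charge sequence, periodic or not, localizes the symmetric copolymer at every positive coupling, and that the localization length diverges as a power along the whole critical line.

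## 1. Introduction and results.

1.1. *The model.* Fix $d\ge2$. A *walk* is a self-avoiding nearest-neighbor path $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\mathbb Z^d$, started at $0$ unless stated otherwise, and $|\gamma|=n$ is its length. The last coordinate $x^d$ of a point $x$ is its *height*. Let $c_n$ be the number of $n$-step walks and let $\mu=\lim c_n^{1/n}$. The *weight* of a set of walks is

$$W(\mathcal A)=\sum_{\gamma\in\mathcal A}\mu^{-|\gamma|}.\tag{1.1}$$

The same notation is used for self-avoiding polygons, counted up to translation. The number of polygons with $n$ edges is $p_n$. Constants $c,C>0$ depend only on $d$ and may change from line to line.

Let $\omega\in\{-1,1\}^{\mathbb N}$ be *centered*, meaning that $N^{-1}\sum_{t\le N}\omega_t\to0$. This covers centered periodic sequences and almost every symmetric i.i.d. sequence. For $\lambda,h\ge0$ set

$$Z_{N,\omega}(\lambda,h)=\mu^{-N}\sum_{|\gamma|=N}\exp\Big(\lambda\sum_{t=1}^N(\omega_t+h)\operatorname{sign}(\gamma_t^d)\Big),\tag{1.2}$$

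and let $\mathbb P_{N,\omega}$ be the corresponding probability on $N$-step walks. The value $\sigma=\operatorname{sign}(0)$ is any fixed number in $[-1,1]$.

With a directed walk in place of $\gamma$, this is the model of Bolthausen and den Hollander [3]. Bolthausen and Giacomin [2] solved it for periodic $\omega$. Their solution uses two features of the directed walk: its excursions are independent, and their lengths have a power-law tail. Excluded volume destroys the first feature. The purpose of this paper is to recover a usable form of the second.

1.2. *The localized region and the critical line.* Define the excess free energy

$$\phi_\omega(\lambda,h)=\limsup_{N\to\infty}\frac1N\log Z_{N,\omega}(\lambda,h)-\lambda h.\tag{1.3}$$

Existence of the limit will not be needed, and all our lower bounds hold for the inferior limit as well. Walks that stay above the interface have growth rate $\mu$, so $\phi_\omega\ge0$. The *localized region* is $\mathcal L=\{\phi_\omega>0\}$.

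PROPOSITION 1.1. *For every centered $\omega$ there is a nondecreasing function $h_c$ with values in $[0,1]$ such that $\mathcal L=\{(\lambda,h):h<h_c(\lambda)\}$. For every $\lambda>0$, $h_c(\lambda)$ is bounded below by a positive number that does not depend on $\omega$.*

1.3. *Power laws for the entropy.* The *span* and the *drop* of a walk are

$$\Delta(\gamma)=\max_{s,t}(\gamma_s^d-\gamma_t^d),\qquad D(\gamma)=\max_{s\le t}(\gamma_s^d-\gamma_t^d).$$

The span of a polygon is defined in the same way. An $n$-step walk is an *$i$-bridge* if $0<\gamma_t^i\le\gamma_n^i$ for $1\le t\le n$. A $d$-bridge is called a *vertical bridge*. The following is our main result.

THEOREM 1.2. *For every $d\ge2$ there are $c,C>0$ such that, for every integer $R\ge2$:*

(i) *for all $n\ge R^C$,*
$$W\big(|\gamma|=n,\ D(\gamma)\le R\big)\le\exp(-nR^{-C});\tag{1.4}$$

(ii) *for some $M\in[R,R^C]$, the vertical bridges of length $M$ and span at least $R$ have weight at least $cM^{-2}$;*

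(iii) *for some $n\in[R,R^C]$, we have $p_n\ge c\,n^{-d-7}\mu^n$.*

Two classical quantities are controlled by this theorem. The first is the entropy lost per step in a slab,

$$\delta_L=-\lim_{n\to\infty}\frac1n\log W\big(|\gamma|=n,\ \Delta(\gamma)\le L\big),$$

where the limit exists by submultiplicativity. The second is the inverse correlation length at fugacity $e^{-\theta}/\mu$,

$$m(\theta)=\liminf_{n\to\infty}-\frac1n\log\sum_{\gamma:\,0\to ne_d}\mu^{-|\gamma|}e^{-\theta|\gamma|}.$$

One expects $\delta_L\approx L^{-1/\nu}$ [4] and $m(\theta)\approx\theta^\nu$, where $\nu$ is the size exponent of the walk.

COROLLARY 1.3. *In every dimension $d\ge2$, for all $L\ge2$ and all small $\theta>0$,*

$$L^{-C}\le\delta_L\le CL^{-1/2},\qquad \theta\le m(\theta)\le\theta^{c}.\tag{1.5}$$

*For large $n$, a uniformly chosen $n$-step walk has span less than $n^c$ with probability at most $e^{-\sqrt n}$.*

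1.4. *Estimates near the critical line.* Let $\phi_\omega(\lambda,h;g)$ be defined like (1.3), with an extra factor $\exp(g|\gamma_N^d|)$ in (1.2). Set

$$g_c=\sup\{g\ge0:\phi_\omega(\lambda,h;g)=\phi_\omega(\lambda,h)\},\qquad \xi_\omega(\lambda,h)=1/g_c .$$

Thus $g_c$ is the force needed to pull the chain away from the interface, and $\xi_\omega$ is the localization length.

THEOREM 1.4. *There are $c,C,\phi_0>0$, depending only on $d$, such that the following hold.*

(i) *If $\omega$ is centered and $0<\phi_\omega(\lambda,h)\le\phi_0$, then*
$$\phi_\omega(\lambda,h)^{-c}\le\xi_\omega(\lambda,h)\le\phi_\omega(\lambda,h)^{-1}.\tag{1.6}$$

(ii) *Let $L\ge2$, $\lambda\le L^{-C}$ and $h\le1$. For large $N$, with $\mathbb P_{N,\omega}$-probability at least $1-\exp(-NL^{-C})$, at least $NL^{-C}$ monomers are at distance more than $L$ from the interface.*

(iii) *For i.i.d. symmetric charges and small $\lambda$, almost surely $\lambda^C\le\phi_\omega(\lambda,0)\le\lambda^2/2$.*

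We will see that $\phi_\omega\le2\lambda(h_c(\lambda)-h)$ in $\mathcal L$. Hence (1.6) gives $\xi_\omega\ge(2\lambda(h_c(\lambda)-h))^{-c}$ near every point of the critical line.

These results fall short of the sharp asymptotics known in the directed case. Our exponents are far from the predicted ones. For periodic charges we obtain no analog of the law $h_c(\lambda)\sim\text{const}\cdot\lambda^3$ of [2], and we do not prove that $h_c(0+)=0$.

1.5. *On related results.* The self-avoiding model with i.i.d. charges was studied in [17, 18], where a localized phase is shown to exist. For a homopolymer attracted by a penetrable plane, Madras [15] reduced localization at every coupling to a quantitative hypothesis on the span. Our passage from confinement to localization is in the same spirit. The competition between a force and adsorption was analyzed in [11].

For $d\ge5$, Hara and Slade [9] proved $m(\theta)\asymp\theta^{1/2}$. For the honeycomb lattice, exact exponents appear in the preprints [20]. On $\mathbb Z^2$, $\mathbb Z^3$ and $\mathbb Z^4$, the bounds known to us are much weaker than Theorem 1.2:

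(a) $\delta_L$ is positive and tends to zero [8], but the classical arguments give only an exponentially small lower bound;

(b) the Hammersley–Welsh inequality gives a logarithmic upper bound on $m(\theta)$ (see the last remark of [10]);

(c) Kesten's work [12] gives polynomial lower bounds on the numbers of bridges and polygons for infinitely many lengths, without the polynomial control of the gaps in Theorem 1.2.

Sub-ballisticity [6] and its quantitative versions [1, 13] bound the size of the walk from above, which is the opposite direction.

Several ideas below are borrowed. Joining by sliding is due to Madras [14]. Inserting polygons of polynomial weight into a walk is the method of [5]. Lemma 2.2 is the classical construction in [16], Section 3.2. The zigzag decomposition is that of Neveu and Pitman [19]. Cutting a walk at rarely visited levels follows Krachun and Panagiotis [13].

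1.6. *Sketch of the proofs.* Theorem 1.2 is proved by induction on scales. Suppose that polygons of span $r$ have polynomial weight. They can be inserted at many places along a walk, and each insertion creates a descent of size about $r/2$. Walks that go on for a long time without such a descent are therefore negligible.

It follows that a typical walk splits into rising and falling pieces of polynomial length. Since all walks together have infinite weight, these pieces must have weight at least $1/2$. This bound *does not depend on the exponent we started with*. Gluing a few pieces gives polygons at a larger scale with a fixed exponent, so nothing deteriorates along the induction.

Proposition 1.1 needs an estimate in the other direction, namely $\liminf L\delta_L=0$. It is compared with an energy gain of order $1/L$ per step, produced by flipping corners at the interface.

Section 2 contains the geometric lemmas. Theorem 1.2 and Corollary 1.3 are proved in Section 3, Proposition 1.1 in Section 4, and Theorem 1.4 in Section 5.

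## 2. Walks, bridges and polygons.

2.1. *Known facts.* Let $b_n$ be the number of $n$-step $i$-bridges, which does not depend on $i$. We use the following published results. The last four are not needed for Theorem 1.2.

(F1) ([7]; [16], Section 3.1.) We have $e^{-C\sqrt n}\mu^n\le b_n\le\mu^n\le c_n\le e^{C\sqrt n}\mu^n$. There is a map, at most $e^{C\sqrt n}$-to-one, from $n$-step walks to $n$-step walks in $\{x^1\ge0\}$ that leaves all heights unchanged.

(F2) ([12]; [16], Section 4.2.) Call a nonempty $1$-bridge *irreducible* if it is not a concatenation of two nonempty $1$-bridges. Every $1$-bridge is uniquely a concatenation of irreducible ones, and the irreducible ones have total weight $1$.

(F3) ([16], (3.1.13).) For $0<z<1/\mu$, $\sum_nc_nz^n\le z^{-1}\exp(2\sum_nb_nz^n-2)$.

(F4) (Kesten's pattern theorem; [16], Theorem 7.2.3.) Let $P$ be a walk inside a cube that joins two of its corners. An *occurrence* of $P$ in $\gamma$ is a subwalk that is a translate of $P$, with no other vertex of $\gamma$ in the translated cube. There are $a,\eta>0$ such that, for large $n$, the $n$-step walks with fewer than $an$ occurrences have weight at most $e^{-\eta n}$.

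(F5) ([6], Theorem 1.1.) For every $v>0$, the weight of the $n$-step walks that reach distance $vn$ from the origin is exponentially small in $n$.

A *crossing* is a walk, possibly empty, all of whose heights lie between those of its two endpoints. It is *upward* if it does not end below its starting point. Putting a vertical step in front of an upward crossing produces a vertical bridge. Therefore

$$W(\text{crossings of length}\le n)\le2\mu\,W(\text{bridges of length }1,\dots,n+1)\le2\mu(n+1).\tag{2.1}$$

2.2. *Joining a polygon to a walk.* Distances are taken in the $\ell^1$ norm. Put $k=2d$.

LEMMA 2.1. *There is $K=K(d)\ge2k+1$ with the following property. Let a walk $\gamma$ and a polygon $\Gamma$ be at distance exactly $2k$, with both endpoints of $\gamma$ at distance more than $2k$ from $\Gamma$. Then one or two consecutive steps of $\gamma$ can be replaced by a subwalk, called the detour, so that the result is self-avoiding and:*

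(a) *the detour has at most $|\Gamma|+K$ steps and stays within distance $2k+1$ of $\Gamma$;*

(b) *the detour has drop at least $(\Delta(\Gamma)-4)/2$;*

(c) *given the detour, there are at most $K$ possibilities for $\Gamma$ and the replaced steps.*

PROOF. Let $o$ be the midpoint of a shortest lattice path from $\gamma$ to $\Gamma$, and let $S_j$ be the sphere of radius $j$ around $o$. Both $\gamma$ and $\Gamma$ meet $S_k$ and avoid the open ball of radius $k$. The endpoints of $\gamma$ are not on $S_k$.

Let $A$ be $\gamma$ or $\Gamma$. Each vertex of $A\cap S_k$ is joined by two edges of $A$ to $S_{k+1}$. Let $V\subset S_{k+1}$ be the set of vertices reached in this way. We claim that some $w\in V$ has either two edges of $A$ leading to $S_k$, or a lattice neighbor in $S_k\setminus A$.

If not, then $|V|=2|A\cap S_k|$, and all neighbors in $S_k$ of points of $V$ belong to $A$. Let each $w\in V$ send mass $|w^i-o^i|/(k+1)$ to the neighbor obtained by moving its $i$th coordinate towards $o^i$. Each $w$ sends total mass $1$. A point of $S_k$ receives at most $(k+2d)/(k+1)<2$. This is a contradiction, and the claim follows.

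In the first case of the claim, delete $w$. In the second, replace the edge of $A$ from $w$ to $S_k$ by an edge from $w$ to the vacant neighbor. Either way, $A$ is opened and has two loose ends on $S_k$. Do this for both $\gamma$ and $\Gamma$. The two modifications do not meet, since $\gamma$ and $\Gamma$ are at distance $2k\ge8$.

Let $G$ be the graph induced by the open ball and the four loose ends. Two distinct points of $S_j$, $j\ge2$, can be given distinct neighbors in $S_{j-1}$. Indeed, a point with only one such neighbor lies on an axis through $o$, and two such points have different neighbors. So each pair of loose ends is joined to $S_1$ by two disjoint paths in $G$.

After any one vertex is removed, the remaining points of $S_1$ are still connected to each other, through $o$ or through $S_2$. Hence no single vertex separates the two pairs. By Menger's theorem, two disjoint paths in $G$ join one pair to the other. Adding them gives a walk.

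The detour consists of an arc of $\Gamma$ that omits at most two edges, preceded and followed by paths of bounded length within distance $k+1$ of $o$. This gives (a) and (c). The detour has span at least $\Delta(\Gamma)-2$, and the heights of its endpoints differ by at most $2$. Comparing its start with its lowest point, and its highest point with its end, gives (b). □

2.3. *Closing bridges into polygons.*

LEMMA 2.2. *Let $\mathcal B$ be a set of vertical bridges of length $M$ and span at least $H$. The polygons of length $2M+2$ and span at least $H$ have weight at least $cM^{-d-3}W(\mathcal B)^2$.*

PROOF. By the Cauchy–Schwarz inequality, at least $|\mathcal B|^2/(2M+1)^d$ ordered pairs $\gamma,\gamma'\in\mathcal B$ have a common endpoint $x$. For each $x$, fix $v\ne0$ orthogonal to $x$ and a unit lattice vector $e$ with $v\cdot e>0$.

Repeating $\gamma$ periodically gives a self-avoiding path along which $v\cdot\gamma_t$ is periodic. Its $M$ steps following a maximum form, after translation, a walk from $0$ to $x$ in $\{z:v\cdot z\le0\}$. Using a minimum for $\gamma'$, we get a walk from $e$ to $x+e$ in $\{z:v\cdot z\ge v\cdot e\}$. Two extra edges close these walks into a polygon of span at least $x^d\ge H$.

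The pair is determined by the polygon, one of its oriented edges and the two cyclic shifts. So each polygon arises from at most $CM^3$ pairs. □

## 3. From polygons to power laws: the proof of Theorem 1.2.

Write $w_n(R)=W(|\gamma|=n,\ D(\gamma)\le R)$. For an integer $R\ge1$ and for $\rho\ge2$, $0<q\le1$, consider the hypothesis

$$W\big(\text{polygons with }|\Gamma|\le\rho\text{ and }\Delta(\Gamma)\ge2R+5\big)\ge q.\tag{3.1}$$

It forces $R\le\rho$.

3.1. *Inserting polygons.*

LEMMA 3.1. *There is $C_1=C_1(d)$ such that, if (3.1) holds and $n_0=\lceil(\rho/q)^{C_1}\rceil$, then*

$$w_n(R)\le\exp(-n^{1/(2d)})\quad\text{for }n\ge n_0,\qquad\sum_{n\ge n_0}w_n(R)\le\tfrac12.\tag{3.2}$$

PROOF. Put $\ell=\lceil\rho\rceil+K$ and $J=\lfloor n^{1/d}/(10\ell)\rfloor$. If $C_1$ is large, then $J\ge1$.

*Step 1: the insertions.* Let $\gamma$ have $n$ steps and drop at most $R$. Some coordinate $i$ takes at least $n^{1/d}$ values along $\gamma$. We can therefore choose, by a fixed rule, $J$ vertices of $\gamma$ whose $i$th coordinates differ by more than $2\ell$ from each other, and by more than $\ell$ from those of the endpoints. Around each of them, consider the slab of half-width $\ell$ orthogonal to $e_i$. These slabs are disjoint.

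Select $j$ of the $J$ vertices, and a polygon as in (3.1) for each one. Place the polygon so that it passes through the selected vertex. Slide it in a fixed coordinate direction other than $e_i$ until its distance from $\gamma$ first equals $2k$, and apply Lemma 2.1. Each operation takes place inside its own slab, so all $j$ can be performed together.

The resulting walk $\gamma'$ has at most $n+j\ell\le2n$ steps. Its drop is at most $R+2\ell\le3\ell$, since each detour has at most $\ell$ steps. By Lemma 2.1(b), each detour has drop larger than $R$.

*Step 2: the number of preimages.* Let $T$ be the set of times $t$ such that the part of $\gamma'$ between times $t$ and $(t+\ell)\wedge|\gamma'|$ has drop larger than $R$. Every detour starts at a time in $T$. Conversely, such a window cannot be a subwalk of $\gamma$, so it contains a step of a detour. Hence $|T|\le2\ell j$.

Given $\gamma'$, there are thus at most $\binom{2\ell j}{j}\le(2e\ell)^j$ choices for the starting times of the detours, and at most $\ell^j$ for their lengths. By Lemma 2.1(c), at most $K^j$ further choices determine $\gamma$, the polygons and the selected vertices. Summing weights gives

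$$w_n(R)\binom Jj(\mu^{-K}q)^j\le(2eK\ell^2)^j\,W\big(|\gamma'|\le2n,\ D(\gamma')\le3\ell\big).\tag{3.3}$$

*Step 3: the right-hand side.* Cut $\gamma'$ at the last time its height is minimal. Cut the later part at its last maximum, then at the last minimum after that, and so on. Treat the earlier part in the same way, backwards in time.

All pieces are crossings. On each side, their spans are strictly decreasing from the second piece on, and the second has span at most $3\ell$. There are therefore at most $7\ell$ pieces. By (2.1), the weight on the right of (3.3) is at most $(2\mu(2n+1))^{7\ell}$.

Take $j=\lfloor Jq/(2e^2K\mu^K\ell^2)\rfloor$ and use $\binom Jj\ge(J/j)^j$. We obtain

$$w_n(R)\le\exp\big(C\ell\log n-c\,q\,\ell^{-3}n^{1/d}\big).$$

For $n\ge n_0$ we have $\rho/q\le n^{1/C_1}$ and $n\ge2^{C_1}$. Both bounds in (3.2) follow if $C_1$ is large enough. □

3.2. *Cutting a walk into zigzags.*

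LEMMA 3.2. *Assume (3.1). There is $M$ with $R<M<n_0$ such that the vertical bridges of length $M+1$ and span larger than $R$ have weight at least $1/(4\mu M^2)$.*

PROOF. Let $\gamma$ have span larger than $R$. Consider sequences of times $t_0<\dots<t_I$ whose successive height increments alternate in sign and exceed $R$ in absolute value. Choose one with $I$ maximal and, subject to this, with the largest sum of absolute increments.

Suppose that the increment over $[t_i,t_{i+1}]$ is positive. This piece is a crossing, since otherwise moving $t_i$ or $t_{i+1}$ would increase the sum. Its drop is at most $R$, since otherwise two more times could be inserted. Falling pieces have the mirror properties.

The part before $t_0$ has span at most $R$. For example, if the first increment is positive, a vertex below $\gamma_{t_0}$ would increase the sum, and a vertex more than $R$ above it would lengthen the sequence. The same holds for the part after $t_I$.

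Let $V$ be the weight of all walks of span at most $R$. It is finite by (3.2). Let $Q$ be the weight of the upward crossings with span larger than $R$ and drop at most $R$. The decomposition gives

$$\infty=\sum_nc_n\mu^{-n}\le V+2V^2\sum_{I\ge1}Q^I,$$

so $Q\ge1$. By (3.2), crossings of length less than $n_0$ contribute at least $1/2$ to $Q$. Since $\sum_M M^{-2}<2$, those of some length $M<n_0$ contribute at least $1/(4M^2)$. Necessarily $M>R$. Put a vertical step in front of each of them. □

3.3. *The induction on scales.* Set $A=(d+1)(d+40)$. Call an integer $r$ *good* if the polygons of length at most $r^{d+1}$ and span at least $r$ have weight at least $r^{-A}$.

LEMMA 3.3. *There is $R_0=R_0(d)\ge2$ such that, if (3.1) holds with $R\ge R_0$, then some $r'\in[9R,40n_0]$ is good.*

PROOF. Take $M$ from Lemma 3.2. Concatenating nine of the bridges found there gives vertical bridges of length $9(M+1)$ and span at least $9R$, with weight at least $cM^{-18}$. By Lemma 2.2, the polygons of length $n=18M+20$ and span at least $9R$ have weight at least $cM^{-d-39}$.

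Every polygon of length $n$ has extent at least $\lceil n^{1/d}\rceil-1$ in some coordinate. By symmetry, this coordinate is the last one for at least a fraction $1/d$ of them. Put

$$r'=\max\{9R,\ \lceil n^{1/d}\rceil-1\}\le n\le40n_0 .$$

The polygons of length $n$ and span at least $r'$ have weight at least $cM^{-d-39}$. If $R_0$ is large, then $M\le n\le(r'+1)^d\le(r')^{d+1}$, and this weight is at least $(r')^{-A}$. □

PROOF OF THEOREM 1.2. For $R=R_0$, hypothesis (3.1) holds for some $\rho$ and $q$, as a single rectangle shows. So there is a good $r_1\ge9R_0$.

Suppose that $r\ge9R_0$ is good. Then (3.1) holds with $R=\lfloor r/3\rfloor$, $\rho=r^{d+1}$ and $q=r^{-A}$. Lemma 3.3 gives a good $r'$ with $2r\le r'\le r^{C_2}$, where $C_2$ depends only on $d$. Iterating from $r_1$, we find that for every $R\ge2$ there is a good $r\in[2R+5,R^C]$. Thus (3.1) holds for every $R\ge2$, with $n_0\le R^C$.

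For (i), write $n\ge n_0$ as a sum of $\lfloor n/n_0\rfloor$ integers, each at least $n_0$. The sequence $w_n(R)$ is submultiplicative, so (3.2) gives $w_n(R)\le e^{-\lfloor n/n_0\rfloor}\le e^{-n/(2n_0)}$. Part (ii) is Lemma 3.2. Part (iii) follows from (ii) and Lemma 2.2. □

PROOF OF COROLLARY 1.3. Since $D\le\Delta$, (1.4) gives $\delta_L\ge L^{-C}$. Applied with $R=\lfloor n^{1/(2C)}\rfloor$, and combined with $c_n\ge\mu^n$, it also gives the last assertion.

For the upper bound on $\delta_L$ we may assume $L\ge4$. Concatenate $1$-bridges of length $n=\lfloor L/4\rfloor$, each time using only those whose height increment does not have the same strict sign as the current height. At least $b_n/2$ choices are available each time, and the span stays at most $4n$. By (F1), $\delta_L\le CL^{-1/2}$.

A walk from $0$ to $ne_d$ has at least $n$ steps, so $m(\theta)\ge\theta$. Finally, take $R$ and $M$ as in Theorem 1.2(ii). For some $x$ with $x^d\ge R$, the vertical bridges of length $M$ ending at $x$ have weight at least $cM^{-d-2}$. Concatenate them alternately with their images under reflection of the first $d-1$ coordinates. This reaches every multiple of $2x^de_d$, and yields

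$$m(\theta)\le\frac{\theta M+C\log M}{R}.$$

Choose $R$ to be a small negative power of $\theta$, so that $\theta M\le1$. Then $m(\theta)\le\theta^c$ for small $\theta$. □

## 4. Existence and positivity of the critical line.

4.1. *Confinement is cheaper than $1/L$.* We first prove the following.

PROPOSITION 4.1. $\liminf_{L\to\infty}L\delta_L=0$.

By (F2), the weights define a probability $\mathbf P$ on irreducible $1$-bridges. Set $p(L)=\mathbf P(\Delta>L)$ and $U(L)=1/p(L)$. Note that $p(L)>0$ and $U(L)\to\infty$.

LEMMA 4.2. *For every $L\ge1$,*

$$\mathbf E\big[e^{\delta_{6L}|\gamma|}-1;\ \Delta\le L\big]\le2p(L)+L^{-2}\,\mathbf E[\Delta^2;\ \Delta\le L].\tag{4.1}$$

PROOF. Let $0\le\theta<\delta_{6L}$, and let $Y$ be the final height of $\gamma$. For integers $|x|,|x'|<2L$ put

$$T(x,x')=\mathbf E\big[e^{\theta|\gamma|};\ \Delta\le L,\ Y=x'-x\big].$$

This matrix is symmetric, by vertical reflection. The entries of its powers count distinct walks of span at most $6L$, so $\sum_jT^j$ is finite. Hence $\langle f,Tf\rangle\le\|f\|^2$ for every $f$.

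Take $f(x)=(2L-|x|)_+$ and let $\kappa(y)=\langle f,f(\cdot+y)\rangle/\|f\|^2$. We have $\|f\|^2\ge16L^3/3$ and $\|f-f(\cdot+y)\|^2\le4Ly^2$. On $\{\Delta\le L\}$ it follows that $\kappa(Y)\ge1-\Delta^2/(2L^2)\ge1/2$. Therefore

$$1\ge\mathbf E[e^{\theta|\gamma|}\kappa(Y);\Delta\le L]\ge1-p(L)-\frac{\mathbf E[\Delta^2;\Delta\le L]}{2L^2}+\frac12\mathbf E[e^{\theta|\gamma|}-1;\Delta\le L].$$

Let $\theta$ increase to $\delta_{6L}$. □

We also need two bounds in terms of $U$. All irreducible pieces of a $1$-bridge of length at most $n$ have span at most $n$, so such bridges have weight at most $\sum_j(1-p(n))^j=U(n)$. Next, for $z=e^{-1/n}/\mu$,

$$\sum_jb_jz^j=\big(1-\mathbf Ee^{-|\gamma|/n}\big)^{-1}\le2U(n).$$

By (2.1) and (F3), we get

$$W(\text{crossings of length}\le n)\le2\mu U(n+1),\qquad W(|\gamma|\le n)\le\mu e^{4U(n)}.\tag{4.2}$$

LEMMA 4.3. *Let $s\ge1$ and $1\le M\le L/2$ be integers, and let $n=sL$. Then*

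$$W\big(|\gamma|\le n,\ \Delta(\gamma)\ge L\big)\le\mu^2e^{8U(n)}\Big[\frac{2M}{L}\big(2\mu U(n+1)\big)^{4s}\Big]^M.\tag{4.3}$$

PROOF. Such a walk visits at least $L+1$ heights, and at most $L/2$ of them more than $2s$ times. Mark $M$ of the visited heights that are visited at most $2s$ times. This can be done in at least $(L/(2M))^M$ ways.

Cut the walk at all its visits to marked heights. Apart from the first and last pieces, there are at most $2sM$ pieces. Each is either a crossing, or returns to its initial height from one side and so splits into two crossings.

Padding with empty crossings, we encode the marked walk by two walks and $2sM$ pairs of crossings. The code determines the walk and the marks. Apply (4.2). □

PROOF OF PROPOSITION 4.1. Suppose that $\delta_{6L}\ge b/L$ for some $b>0$ and all large $L$.

*Step 1: $p$ varies slowly.* Let $\bar\Delta(L)=\mathbf E[\Delta;\Delta\le L]$. By (4.1),

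$$b\,\mathbf E[|\gamma|;\Delta\le L]\le2Lp(L)+L^{-1}\mathbf E[\Delta^2;\Delta\le L].\tag{4.4}$$

If $\mathbf E\Delta$ were finite, the right-hand side would tend to zero. So $\bar\Delta(L)\to\infty$.

By (F5), $\mathbf E[\Delta;\ |\gamma|\le s\Delta]<\infty$ for every $s$. Hence $\mathbf E[|\gamma|;\Delta\le L]/\bar\Delta(L)\to\infty$. The last term in (4.4) is at most $\bar\Delta(L)$, and we conclude that $\bar\Delta(L)=o(Lp(L))$. In particular,

$$p(L)-p(2L)\le\bar\Delta(2L)/L=o(p(2L)).$$

Moreover, (4.1) becomes, for large $L$,

$$\mathbf E\big[e^{b|\gamma|/L}-1;\ \Delta\le L\big]\le3p(L).\tag{4.5}$$

Put $u_j=\log U(2^j)$. Then $u_{j+1}-u_j\to0$, so $u_j=o(j)$. The second bound in (4.2), with $c_n\ge\mu^n$, gives $u_j\ge\log j-C$.

*Step 2: a recursion.* Let $L=2^j$, $s=\lfloor j/(100u_j)\rfloor$ and $n=sL$. Then $s\to\infty$, and $s\le j$ for large $j$. Also $\log U(n+1)\le u_j+o(\log j)\le2u_j$, which gives $(2\mu U(n+1))^{4s}\le L^{1/4}$.

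With $M=\lfloor\sqrt L\rfloor$, the right-hand side of (4.3) is at most $e^{-\sqrt L/2}$ for large $j$. This bounds the probability that $\Delta>L$ and $|\gamma|\le n$. For longer bridges we use (4.5) at scale $2L$. The result is

$$p(L)-p(2L)\le e^{-\sqrt L/2}+\frac{3p(2L)}{e^{bs/2}-1}.$$

Dividing by $p(2L)$ shows that $u_{j+1}-u_j\le(u_j/j)^2$ for all large $j$. Hence $1/u_j-1/u_{j+1}\le j^{-2}$. Summing, and using $u_j\to\infty$, we get $u_j\ge j-1$ for large $j$. This contradicts $u_j=o(j)$. □

4.2. *The energy gain.*

PROOF OF PROPOSITION 1.1. Since $\omega$ is centered, $\phi_\omega$ is the upper growth rate obtained by replacing $\operatorname{sign}$ with $\operatorname{sign}-1$ in (1.2). Therefore $\phi_\omega$ is nonincreasing and $2\lambda$-Lipschitz in $h$, and it vanishes for $h\ge1$. It is convex and nonnegative in $\lambda$ and vanishes at $\lambda=0$, so it is nondecreasing in $\lambda$.

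This gives the existence and monotonicity of $h_c$, as well as the bound $\phi_\omega\le2\lambda(h_c(\lambda)-h)$ in $\mathcal L$. It remains to bound $\phi_\omega(\lambda,0)$ from below, uniformly in $\omega$.

*Step 1: flippable squares.* Call a unit square parallel to $e_1$ and $e_d$ *flippable* for $\gamma$ if $\gamma$ visits exactly three of its vertices, at consecutive times. A *flip* moves the middle vertex to the vacant one. Apply (F4) to the walk

$$(0,\ e_1,\ 2e_1,\ 2e_1+e_d,\ 2e_1+2e_d)$$

in the cube $\{0,1,2\}^d$. It shows that the $n$-step walks with fewer than $an$ flippable squares have weight at most $e^{-\eta n}$. By Proposition 4.1, we can fix $L$ such that $\delta_L<\eta$ and

$$\varepsilon:=\frac{a\log\cosh(\lambda/2)}{2(L+1)}-\delta_L>0.$$

Divide the squares into four classes, according to the parities of the first and last coordinates of their lowest corner. Squares of the same class are disjoint.

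Given a class and $y_0\in\{0,\dots,L\}$, let $\mathcal S$ be the set of $n$-step walks that start at $y_0e_d$, stay in $\{x^1\ge0,\ 0\le x^d\le L\}$, and have at least $an/4$ flippable squares in that class. Walks of length $n$ and span at most $L$ have weight at least $e^{-\delta_Ln}$, by submultiplicativity. Using (F1), we can thus choose the class and $y_0$ so that $W(\mathcal S)\ge e^{-\delta_Ln-o(n)}$. Flips in the chosen class commute, preserve $\mathcal S$, and do not change which squares of the class are flippable.

*Step 2: placing the interface.* Let $u\in\{0,\dots,L\}$. Put in front of each $\gamma\in\mathcal S$ a fixed path of $L+1$ steps that starts at height $u$ and lies in $\{x^1<0\}$ until its last vertex. With $N=n+L+1$ and

$$H_u(\gamma)=\sum_{t=1}^n\omega_{t+L+1}\operatorname{sign}(\gamma_t^d-u),$$

we obtain $\log Z_{N,\omega}(\lambda,0)\ge\log W(\mathcal S)+\log\langle e^{\lambda H_u}\rangle-O(1)$. Here $\langle\cdot\rangle$ is the uniform average over $\mathcal S$.

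Flipping a square $q$ with heights $y_q$ and $y_q+1$ changes $H_u$ by $\pm g_u(q)$, where $g_u(q)=\operatorname{sign}(y_q+1-u)-\operatorname{sign}(y_q-u)$. Average first over the flips and then use Jensen's inequality:

$$\log\langle e^{\lambda H_u}\rangle\ge\lambda\langle H_u\rangle+\Big\langle\sum_q\log\cosh\big(\lambda g_u(q)/2\big)\Big\rangle.\tag{4.6}$$

The sum runs over the flippable squares of the class. The same bounds hold for the mirror image of $\mathcal S$ under $x^d\mapsto L-x^d$.

We average these $2(L+1)$ bounds. For $0\le y\le L$,

$$\sum_{u=0}^L\big[\operatorname{sign}(y-u)+\operatorname{sign}(L-y-u)\big]=2\sigma,$$

so the first terms in (4.6) contribute $o(n)$, because $\omega$ is centered. For each $q$, the values $u=y_q$ and $u=y_q+1$ give $g_u(q)=1-\sigma$ and $g_u(q)=1+\sigma$. By convexity, these two values contribute at least $2\log\cosh(\lambda/2)$. Altogether, $\log Z_{N,\omega}(\lambda,0)\ge\varepsilon n-o(n)$. Hence $h_c(\lambda)\ge\varepsilon/(2\lambda)$. □

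## 5. Power laws for the copolymer: the proof of Theorem 1.4.

5.1. *The localization length.* Cut the walk at its last visit to height zero, say at time $t$. The remaining monomers lie on one side of the interface. Since $h\ge0$ and $\omega$ is centered, their contribution to the exponent is at most $(\lambda h+g)(N-t)+o(N)$, uniformly in $t$. Thus

$$\phi_\omega(\lambda,h;g)\le\max\{\phi_\omega(\lambda,h),\,g\},$$

and $g_c\ge\phi_\omega(\lambda,h)$.

For the other bound, let $g$ be small and apply Theorem 1.2(ii) with $R=\lceil g^{-2}\rceil$. Concatenations of the resulting bridges stay above the interface and rise by at least $R$ every $M$ steps. Since $M\le R^C$,

$$\phi_\omega(\lambda,h;g)\ge\frac{gR-C\log M}{M}\ge\frac1M\ge g^{C'}$$

for some $C'=C'(d)$. So every small $g$ with $g^{C'}>\phi_\omega(\lambda,h)$ satisfies $g\ge g_c$. This proves (i).

5.2. *The bulk of the chain.* Let $\beta=(2L)^{-C}$, with $C$ as in Theorem 1.2. By (F1), we can choose an integer $\tau$, at least $(2L)^C$ and at most a fixed power of $L$, such that $\max\{2,c_\tau\mu^{-\tau}\}\le e^{\beta\tau/8}$.

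Cut the walk into $J=\lfloor N/\tau\rfloor$ blocks of $\tau$ steps and a remainder. If fewer than $J/4$ monomers are farther than $L$ from the interface, then at least $J/2$ blocks have span at most $2L$. By (1.4), such walks have weight at most

$$O(1)\cdot2^Je^{\beta\tau J/8}e^{-\beta\tau J/2}\le O(1)\,e^{-\beta N/4},$$

where $O(1)$ does not depend on $N$.

For $h\le1$, each Boltzmann factor lies between $e^{-2\lambda N}$ and $e^{2\lambda N}$, and $c_N\ge\mu^N$. If $\lambda\le\beta/32$, the event therefore has probability $O(e^{-\beta N/8})$. This proves (ii), after enlarging $C$.

5.3. *Random charges.* The expectation of $Z_{N,\omega}(\lambda,0)$ is at most $(\cosh\lambda)^Nc_N\mu^{-N}$. The upper bound in (iii) follows from the Borel–Cantelli lemma.

For the lower bound, apply Theorem 1.2(ii) with $R=\lceil\lambda^{-3}\rceil$ and exchange the coordinates $1$ and $d$. For some $y$, the $1$-bridges of length $M$ that end at height $y$ have weight at least $cM^{-3}$. Following one of them by the vertical mirror image of another shows that the $1$-bridges of length $2M$ ending at height zero have weight at least $cM^{-6}$.

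Let $\mathcal B$ consist of those with at least $cM$ vertices off the interface. By (F4), the others have exponentially small weight if $c$ is small. So $W(\mathcal B)\ge cM^{-6}$ for small $\lambda$, and $\mathcal B$ is invariant under vertical reflection.

For $\gamma\in\mathcal B$, write its energy as $H^0+H^1$, where $H^0$ comes from the vertices on the interface and $H^1$ from the others. By reflection, the partition function of one block is

$$Z^{\mathcal B}=\sum_{\gamma\in\mathcal B}\mu^{-|\gamma|}e^{\lambda H^0(\gamma)}\cosh\big(\lambda H^1(\gamma)\big).$$

Averaging over the charges gives $\mathbb EH^0=0$ and $\mathbb E|H^1|\ge c\sqrt M$. Since $M\ge\lambda^{-3}$, Jensen's inequality yields

$$\mathbb E\log Z^{\mathcal B}\ge c\lambda\sqrt M-C\log M\ge1$$

for small $\lambda$. Walks in $\mathcal B$ can be concatenated freely, and successive blocks see independent charges. The law of large numbers gives $\phi_\omega(\lambda,0)\ge1/(2M)\ge\lambda^C$ almost surely. This completes the proof of Theorem 1.4. □
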